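\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}

\begin{document}

\title[Self-affine sets of critical determinant]
{Self-affine sets of critical determinant: integrality and periodic tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take $m$ affine contractions of $\R^d$ with the same real linear part $M$. Their attractor is a null set when $|\det M|<1/m$, and we study the critical case $|\det M|=1/m$. We prove that the attractor can have interior points if and only if the characteristic polynomial of $M^{-1}$ has integer coefficients, and that whenever it has interior points, it tiles $\R^d$ periodically. Thus the periodic tiling conjecture, which is false in general, holds for all self-affine tiles in all dimensions.

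For the system $\{Mv-u,Mv+u\}$ of Hare and Sidorov, this determines all critical matrices with non-empty interior, and all matrices whose set of uniqueness has positive measure.
\end{abstract}

\maketitle

\section{The critical determinant}\label{sec:critical}

Fix a real $d\times d$ matrix $M$ of spectral radius less than $1$ and distinct vectors $u_1,\dots,u_m\in\R^d$, where $m\ge2$. Let $T$ be the attractor of the iterated function system $\{Mv+u_j\}_{j=1}^m$. Its Lebesgue measure satisfies $|T|\le m|\det M|\,|T|$, so $1/m$ is the smallest value of $|\det M|$ at which interior points can occur. If $|\det M|=1/m$ and $|T|>0$, then $T$ is called a {\em self-affine tile}. No arithmetic assumption is made on $M$ or on the $u_j$.

A set $\La\subset\R^d$ is a {\em tiling set} for $T$ if almost every point lies in exactly one of the sets $T+\la$, $\la\in\La$. It is {\em periodic} if it is invariant under a lattice; lattices always have full rank. By \cite[Theorems~1.1 and~1.2]{LW}, a self-affine tile is the closure of its interior, its boundary is null, and it has a tiling set. In particular, at the critical determinant, positive measure and non-empty interior are equivalent.

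We prove the following.

\begin{thm}\label{thm:main}
Let $|\det M|=1/m$.
\begin{enumerate}
\item The vectors $u_1,\dots,u_m$ can be chosen so that $T$ has non-empty interior if and only if the characteristic polynomial of $M^{-1}$ has integer coefficients.
\item Whenever $T$ has non-empty interior, it has a periodic tiling set.
\end{enumerate}
\end{thm}

\begin{rmk}
In (1), the matrix $M^{-1}$ need not be similar to an integer matrix. The direct sum of a $2\times2$ Jordan block with eigenvalue $\sqrt2$ and $-\sqrt2I_2$ has characteristic polynomial $(x^2-2)^2$, but its minimal polynomial is not rational. In (2), one cannot ask for the tiling set to be a lattice, as the tile $[0,1]\cup[2,3]$ shows.
\end{rmk}

Write $A_M$ for the attractor of $\{Mv-u,Mv+u\}$, where $u$ is a cyclic vector for $M$.

\begin{cor}\label{cor:two}
Let $|\det M|=\frac12$. If the characteristic polynomial of $M^{-1}$ has integer coefficients, then $A_M$ has non-empty interior. Otherwise $A_M$ is a null set. In each dimension, the first case comprises finitely many conjugacy classes.
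\end{cor}

Here is the background. Hare and Sidorov \cite{HS} proved that $A_M$ has non-empty interior if $|\det M|\ge2^{-1/d}$, and noted that it is null if $|\det M|<\frac12$; see \cite{HS2D} for the plane. Corollary~\ref{cor:two} settles the lower end of the remaining range. We make no claim about the interior when $|\det M|>\frac12$. Dimension does not detect the distinction in the corollary: for $M=\operatorname{diag}(\frac23,\frac34)$ the set $A_M$ is null, while it has dimension~$2$ by a theorem of Rapaport \cite{R}.

The questions of which real matrices admit a self-affine tile, and whether every such tile tiles periodically, go back to the work of Kenyon \cite{K} and of Lagarias and Wang \cite{LW}. The case $d=1$ is covered by \cite{LWline}. If $M^{-1}$ is an integer matrix and the vectors $M^{-1}u_j$ form a complete residue system for it, then $T$ is a tile \cite{Ba} and has a lattice tiling \cite{LW2}; see also \cite{CHR}. For self-affine tilings of finite local complexity, the eigenvalues of the expansion are algebraic integers satisfying a Perron condition \cite{KS,Kw}, but the tilings generated by a self-affine tile need not have finite local complexity \cite{K}. We know of no earlier proof of (2) even for integer matrices with arbitrary integer digits. For general tiles, the periodic tiling conjecture holds in $\Z^2$ \cite{Bh} and fails in $\Z^d$ and $\R^d$ for large $d$ \cite{GT}.

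Assume $|\det M|=1/m$, and put $B=M^{-1}$ and $\D=\{Bu_1,\dots,Bu_m\}$. The {\em value} of a word $a_0\dots a_{n-1}$ over $\D$ is $\sum_jB^ja_j$. Let $\D_n$ be the set of values of words of length $n$. Then
\[
B^nT=T+\D_n .
\]
Put $\Delta=\bigcup_n(\D_n-\D_n)$, so that $B\Delta\subset\Delta$. Part (1) will follow from a description of all self-affine tiles.

\begin{thm}\label{thm:flag}
We have $|T|>0$ if and only if the following two conditions hold:
\begin{enumerate}
\item[(a)] $\#\D_n=m^n$ for all $n$;
\item[(b)] there are $B$-invariant subspaces $\R^d=V_0\supset\dots\supset V_s=\{0\}$ and lattices $L_i\subset V_i/V_{i+1}$ such that $BL_i\subset L_i$ and the image of $\Delta\cap V_i$ lies in $L_i$.
\end{enumerate}
\end{thm}

Our first tool is Tijdeman's dilation lemma \cite{T}, in the measurable form found in \cite{GGRT}. We include its short proof. Write $\delta_F=\sum_{f\in F}\delta_f$.

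\begin{lemma}\label{lem:dilation}
Let $F\subset\R^d$ have $m$ elements, and let $E$ be measurable with $\delta_F*1_E=1$ a.e. Then $\delta_{rF}*1_E=1$ a.e. for every integer $r$ coprime to $m$.
\end{lemma}

\begin{proof}
We may assume that $r$ is a prime or $-1$. Put $g=\delta_{rF}*1_E$. If $r$ is prime, then $\delta_{rF}\equiv\delta_F^{*r}\pmod r$, so $g\equiv m^{r-1}\equiv1\pmod r$ and $g\ge1$. If $r=-1$, then $g\le1$, since $(E-f)\cap(E-f')$ is a translate of $(E+f')\cap(E+f)$. In both cases the identity $\delta_F*g=m$ forces $g=1$.
\end{proof}

Let $T$ be a self-affine tile. The set
\[
O=\{v\in\R^d : |T\cap(T+v)|>0\}
\]
is a bounded open symmetric neighbourhood of $0$.

\begin{lemma}\label{lem:key}
Let $a\neq a'$ be words of length $n$, and let $r_0,\dots,r_{n-1}$ be integers coprime to $m$. Then $\sum_jr_jB^j(a_j-a_j')\notin O$. In particular, $\#\D_n=m^n$ and $\Delta\cap O=\{0\}$.
\end{lemma}

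\begin{proof}
The $m^n$ translates of $T$ which cover $B^nT$ are essentially disjoint, by volume. Hence, for a tiling set $\La$,
\[
1_T*\delta_\D*\delta_{B\D}*\dots*\delta_{B^{n-1}\D}*\delta_{B^n\La}=1\quad\text{a.e.}
\]
If we omit one of the finite factors, what remains is an indicator function. So Lemma~\ref{lem:dilation} lets us replace $B^j\D$ by $r_jB^j\D$, for each $j$ in turn. Thus the sets $T+\sum_jr_jB^ja_j$ are essentially disjoint for distinct words $a$.
\end{proof}

For a subspace $V$, let $G_V$ be the group generated by $\Delta\cap V$. Call $V$ {\em separated} if $\Delta\setminus V$ is bounded away from $V$. Note that if $V$ is separated, $U\subset V$, and $G_V$ projects onto a lattice in $V/U$, then $U$ is separated.

Let $V$ be $B$-invariant. We call a sequence $e_1,e_2,\dots$ of non-zero vectors of $V$ {\em spaced} if there are $0=n_0<n_1<\cdots$ with
\[
e_i\in B^{n_{i-1}}(\D_{n_i-n_{i-1}}-\D_{n_i-n_{i-1}}).
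\]
That is, the $e_i$ are differences of words which occupy consecutive blocks of positions. A spaced sequence $e_1,\dots,e_k$ can be continued by any non-zero element of $B^{n_k}(\Delta\cap V)$, and these elements generate $B^{n_k}G_V$.

\begin{prop}\label{prop:step}
Let $T$ be a self-affine tile, and let $V\ne\{0\}$ be $B$-invariant and separated. Let $V'$ be the identity component of the closure of $G_V$. Then $V'$ is a proper, $B$-invariant, separated subspace of $V$. The group $G_V$ projects onto a lattice in $V/V'$, and $G_V\cap V'$ is dense in $V'$.
\end{prop}

\begin{proof}
By the structure of closed subgroups of $V$, and since $BG_V\subset G_V$, it suffices to show that $G_V$ spans $V$ and is not dense in it.

Let $V^\circ$ be the span of $G_V$; it is $B$-invariant. The image of $\D_n$ in $\R^d/V$ is uniformly discrete and lies in the image of a translate of $B^nT$. By volume, it has $O(|\det B_{\R^d/V}|^n)$ points. Each class of $\D_n$ modulo $V$ is uniformly discrete and lies in a translate of $B^n((T-T)\cap V^\circ)$, so it has $O(|\det B_{V^\circ}|^n)$ points. Since $\#\D_n=|\det B|^n$, we get $|\det B_V|\le|\det B_{V^\circ}|$. As $B$ is expanding, $V^\circ=V$.

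Suppose that $G_V$ is dense in $V$. Then so is each $B^nG_V$. Choose a spaced sequence $e_1,\dots,e_{k_0}$ which spans $V$. Only countably many non-zero linear functionals $\xi$ on $V$ take integer values on these vectors. For each of them in turn, append a vector $e$ with $\xi(e)\notin\Z$. The resulting spaced sequence generates a group with trivial annihilator, that is, a dense subgroup of $V$.

Put $H_k=m(\Z e_1+\dots+\Z e_k)$. The union of the $H_k$ is dense and $H_{k_0}$ contains a lattice of $V$. By compactness, $V\subset H_k+O$ for some $k$. Hence there are integers $t_i$ with
\[
\sum_{i=1}^k(1+mt_i)e_i\in O .
\]
This contradicts Lemma~\ref{lem:key}, applied with $r_j=1+mt_i$ on the $i$th block.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
If $|T|>0$, then (a) holds by Lemma~\ref{lem:key}. For (b), start from $V_0=\R^d$ and take $V_{i+1}=V_i'$ in Proposition~\ref{prop:step}.

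Conversely, (a) and (b) give $\delta>0$ such that
\begin{equation}\label{eq:sep}
\text{distinct words of equal length have values more than $2\delta$ apart.}
\end{equation}
Let $K$ be the ball of radius $\delta$ about $0$. Then $M^n(\D_n+K)$ has measure $|K|$, and for large $n$ it lies in any given neighbourhood of $T$. Thus $|T|\ge|K|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(1)]
If $|T|>0$, then $B$ acts on each $V_i/V_{i+1}$ by an integer matrix, so its characteristic polynomial has integer coefficients.

Conversely, let this polynomial be $q_0\cdots q_{s-1}$, with $q_i\in\Z[x]$ monic and irreducible. Choose real invariant subspaces $\R^d=V_0\supset\dots\supset V_s=\{0\}$ so that $B$ has characteristic polynomial $q_i$ on $V_i/V_{i+1}$. As $q_i$ has simple roots, the induced map is similar to the companion matrix of $q_i$, so it maps some lattice $L_i$ into itself. Lift a complete residue system for $L_i/BL_i$ to a set $\mathcal R_i\subset V_i$, and put $\D=\mathcal R_0+\dots+\mathcal R_{s-1}$. For two distinct words of equal length, take the least $i$ for which their $\mathcal R_i$-components differ. The difference of their values lies in $V_i$ and projects to a non-zero element of $L_i$. So $\#\D=m$ and \eqref{eq:sep} holds, whence $|T|>0$.
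\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
The null case follows from Theorem~\ref{thm:main}~(1). If the polynomial has integer coefficients, then $L=\Z[B]u$ is a lattice, and $\{0,u\}$ is a complete residue system for $L/BL$. This gives \eqref{eq:sep} for $\D=\{\pm Bu\}$. Finally, the roots have modulus at most $2$, so there are finitely many such polynomials, and a matrix with a cyclic vector is determined up to conjugacy by its characteristic polynomial.
\end{proof}

\begin{rmk}
For $d=2$ the polynomials in Corollary~\ref{cor:two} are $x^2-2$ and $x^2+tx+2$ with $|t|\le2$. More generally, if $m$ is prime, then $s=1$ in Theorem~\ref{thm:flag}. So every self-affine tile with a prime number of maps has, in suitable affine coordinates, an integer matrix $B$ and integer digits.
\end{rmk}

\section{The set of uniqueness}

An {\em address} of $x\in A_M$ is a sequence of signs $a_k$ with $x=\sum_{k\ge0}a_kM^ku$. Let $\U_M$ be the set of points with exactly one address. Hare and Sidorov \cite{HS} showed that $\U_M$ has positive Hausdorff dimension outside an explicit class of matrices. We can now say when it has positive measure. For $d=1$, the first assertion below is due to Sidorov \cite{Si}.

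\begin{thm}
If $|\det M|>\frac12$, then Lebesgue almost every point of $A_M$ has a continuum of addresses. The set $\U_M$ has positive measure if and only if $|\det M|=\frac12$ and the characteristic polynomial of $M^{-1}$ has integer coefficients.
\end{thm}

\begin{proof}
Let $F_w$ be the composition of the two maps along a finite word $w$, and put $J=(MA_M-u)\cap(MA_M+u)$. Then $\U_M=A_M\setminus\bigcup_wF_w(J)$ and $|J|=(2|\det M|-1)|A_M|$. If $|\det M|=\frac12$, then $|\U_M|=|A_M|$, and Corollary~\ref{cor:two} applies.

It remains to treat the case $|\det M|>\frac12$, $|A_M|>0$, where $|J|>0$. Let $K$ be a ball about $0$ containing $A_M-A_M$. For $x\in A_M$, the set $x+M^nK$ contains $F_w(J)$ for some $w$ of length $n$. So the average of $1_{\U_M}$ over $x+M^nK$ is at most $1-|J|/|K|$. These averages tend to $1_{\U_M}$ in $L^1$, whence $|\U_M|=0$. A point with an isolated address lies in some $F_w(\U_M)$. Therefore the set of addresses of almost every point is perfect.
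\end{proof}

\section{Periodic tilings}\label{sec:periodic}

From now on $T$ is a self-affine tile. The tilings obtained by inflating $T$ need not be periodic. In an example of Kenyon \cite{K}, $B=3I_2$ and $\D$ is a $3\times3$ grid with one row moved sideways by an irrational amount. The rows of the resulting tiling are shifted irregularly, but they can be slid into periodic position. We will show that a similar rearrangement is always possible.

Let $\om=(\om_j)_{j\in\Z}$ be independent and uniformly distributed in $\D$, and let $\sigma$ be the left shift. The point $x_n=\sum_{j<n}B^j\om_j$ is uniformly distributed in $B^nT$. Define the increasing union
\[
\La=\La(\om)=\bigcup_{n\ge0}(\D_n-x_n).
\]
Since $|\partial T|=0$, the set $B^nT-x_n$ contains any given ball with probability tending to $1$. So $\La$ is almost surely a tiling set, and with probability tending to $1$ it agrees with $\D_n-x_n$ on any given ball. For fixed $v$, the total variation distance between the laws of $x_n$ and $x_n+v$ tends to $0$. Hence the law of $\La$ is translation invariant. Furthermore,
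\begin{equation}\label{eq:subst}
\La-\La\subset\Delta,\qquad \La(\om)=\D+B\La(\sigma\om).
\end{equation}
The point $\la_0=-x_0$ lies in $\La$, and $0\in T+\la_0$. If $\om'$ differs from $\om$ in finitely many non-negative positions and $v=\sum_jB^j(\om_j'-\om_j)$, then
\begin{equation}\label{eq:change}
\la_0+v\in\La(\om),\qquad \La(\om')=\La(\om)-v .
\end{equation}

Replacing $(B,\D)$ by $(B^k,\D_k)$ changes neither $T$, nor $\Delta$, nor the law of $\La$. In what follows, {\em invariant} means invariant under some power of $B$. When finitely many invariant subspaces are involved, we pass to a power which preserves them all.

Let $V$ be a subspace. Join $\la,\la'\in\La$ by an edge if $\la-\la'\in O+V$. The components $C$ of this graph are the {\em $V$-clusters}, and the sets $T+C$ are the {\em $V$-regions}. Up to null sets, which we ignore when speaking of regions, these are the minimal non-empty unions of tiles preserved by all translations in $V$.

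The edges depend only on positions modulo $V$. So a translation $p$ which preserves $\La+V$ permutes the sets $C+V$, and it permutes the regions accordingly. Indeed, if $C+V+p=C'+V$, then $T+C+p$ is covered by countably many $V$-translates of tiles of $T+C'$, so it lies in $T+C'$; the converse is symmetric.

We call $V$ {\em splitting} if it is invariant and separated, and almost surely the images of the $V$-clusters in $\R^d/V$ have diameters bounded by a non-random constant. Both $\R^d$ and $\{0\}$ are splitting.

Given a splitting $V$ with $BV=V$, we call an invariant subspace $U\subset V$ {\em periodic} if $G_V$ projects onto a lattice in $V/U$ and, for some $n$, the set $\La+U$ is almost surely preserved by $B^nG_V$. Such a $U$ is separated. The image of $B^nG_V$ in $V/U$ is a lattice $P$, which we call a {\em period lattice}.

\begin{prop}\label{prop:split}
Every splitting subspace $V\ne\{0\}$ has a proper subspace which is periodic and splitting.
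\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(2)]
Proposition~\ref{prop:split} gives splitting subspaces
\[
\R^d=U_0\supsetneq U_1\supsetneq\dots\supsetneq U_s=\{0\}
\]
and period lattices $P_i\subset U_i/U_{i+1}$. Fix a typical $\La$. Lift a basis of $P_i$ to $U_i$, and let $\widetilde P_i$ be the group it generates. Then $\Gamma_i=\widetilde P_i+\dots+\widetilde P_{s-1}$ is a lattice in $U_i$.

We show by descending induction that each $U_i$-region has a tiling by translates of $T$ which is preserved by $N\Gamma_i$ for some $N\ge1$. For $i=s$, the regions are single tiles. Let $i<s$, and let $R$ be a $U_i$-region. It is a disjoint union of $U_{i+1}$-regions, and $\widetilde P_i$ permutes them. The action is free, because these regions are bounded modulo $U_{i+1}$. It has finitely many orbits, because $R$ is bounded modulo $U_i$ and $U_{i+1}$ is separated.

Take one region from each orbit and tile it by the inductive hypothesis, with a common $N$. Translating these tilings by $\widetilde P_i$, we obtain a tiling of $R$ preserved by $\widetilde P_i+N\Gamma_{i+1}\supset N\Gamma_i$. For $i=0$, the only region is $\R^d$.
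\end{proof}

It remains to prove Proposition~\ref{prop:split}. Fix a splitting $V\ne\{0\}$ with $BV=V$. Call an invariant subspace $U\subset V$ {\em untwisted} if
\[
B^k(G_V\cap U)\subset G_U\quad\text{for some $k\ge1$ with $B^kU=U$.}
\]
In Section~\ref{sec:clusters} we show that either the proposition holds or every periodic subspace is untwisted. In Section~\ref{sec:spectrum} we show that in the latter case $\{0\}$ is periodic.

\section{Clusters}\label{sec:clusters}

\begin{lemma}\label{lem:span}
Let $U\subset V$ be periodic. There is a periodic splitting subspace $U^+$, with $U\subset U^+\subset V$, such that almost surely the $U$-clusters and the $U^+$-clusters coincide.
\end{lemma}

\begin{proof}
Let $P$ be a period lattice. Modulo $U$, the set $\La$ is uniformly discrete, and the edges defining the $U$-clusters have bounded length. Each $V$-cluster consists, modulo $U$, of a bounded number of $P$-orbits, which have representatives within bounded distance of one another. So the graph on it is one of finitely many $P$-periodic graphs on sets $\{1,\dots,l\}\times P$.

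A component of such a graph is a finite union of orbits of its stabilizer. Hence the stabilizer $P_C\subset P$ of a $U$-cluster $C$ belongs to a fixed finite list. If $U_C\subset V$ is the preimage of the span of $P_C$, then $C$ has uniformly bounded diameter modulo $U_C$.

Let $C$ be the cluster of $\la_0$, and put $R(\om)=T+C$ and $U(\om)=U_C$. By \eqref{eq:subst}, the set $BR(\sigma\om)$ is a union of tiles of $\La(\om)$. It is preserved by $U$ and contains $T+\la_0$, so it contains $R(\om)$. It follows that
\[
U(\om)\subset BU(\sigma\om).
\]
The dimensions of the two sides have the same distribution, so equality holds almost surely. Thus $B$ permutes the finitely many essential values of $U(\om)$, and $U(\om)$ is invariant under a power of $\sigma$. By ergodicity it is almost surely a constant $U^+$, and $BU^+=U^+$. By translation invariance, almost surely $U_C=U^+$ for every cluster $C$.

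The groups on our list which span $U^+/U$ intersect in a lattice of $U^+/U$. Its preimage $H\subset U^+$ preserves every $U$-region. Since $B^kR(\sigma^k\om)$ is a union of $U$-regions of $\La(\om)$, it is preserved by $H$ as well. Hence, almost surely, $R(\om)$ is preserved by $B^{-k}H$ for all $k$. The translations preserving a measurable set form a closed group, so $R(\om)$ is preserved by $U^+$, and the same holds for every $U$-region.

Therefore the two kinds of clusters coincide, and they are uniformly bounded modulo $U^+$. As $U^+/U$ is spanned by elements of $P$, the subspace $U^+$ is periodic, and in particular separated.
\end{proof}

The next lemma says that tiles whose projections overlap have subtiles whose projections coincide.

\begin{lemma}\label{lem:align}
Let $U$ be $B$-invariant and separated, and let $v\in\Delta\cap(O+U)$. Then $B^kv+b-b'\in U$ for some $k$ and some $b,b'\in\D_k$.
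\end{lemma}

\begin{proof}
Let $\pi$ be the projection to $\R^d/U$. A {\em piece} of level $l$ is a set $M^l(T+a)$ with label $a\in\D_l$. Its {\em subpieces} are the pieces with labels $B^ka+b$, where $k\ge0$ and $b\in\D_k$. Call two pieces {\em unrelated} if they have no subpieces of a common level whose labels are congruent modulo $U$.

Suppose that the lemma fails. Since $|\partial T|=0$, there are then two unrelated pieces whose interiors have intersecting projections. By self-affinity, every piece has two subpieces with this property.

We claim that for each $j$ there are $j$ pairwise unrelated pieces, the projections of whose interiors have a common point. Given such pieces $S_1,\dots,S_j$, let $\Theta$ be the open set common to these projections. Choose a subpiece of $S_j$ which projects into $\Theta$, and replace $S_j$ by two subpieces of it as above. This gives $j+1$ pieces.

Passing to subpieces, we obtain $j$ pairwise unrelated pieces of the same level whose projections have a common point. Let $a_1,\dots,a_j$ be their labels. The points $\pi(a_i)$ are distinct and lie in $\pi(a_1+T-T)$. Since $U$ is separated, $j$ is bounded, a contradiction.
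\end{proof}

\begin{lemma}\label{lem:untwisted}
If $U$ is periodic and $U^+=V$, then $U$ is untwisted.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:main}~(1), the matrix $B$ satisfies a monic integer polynomial. So $\Delta$ generates a finitely generated group, and $G_V$ is finitely generated. Build a spaced sequence in $V$ by appending, as long as possible, a vector outside the group generated so far. The process stops, and gives $e_1,\dots,e_l$ and $N=n_l$ with
\begin{equation}\label{eq:rich}
B^NG_V\subset\Z e_1+\dots+\Z e_l .
\end{equation}
Write each $e_i$ as a difference of two words on its block, and let $a$ be the concatenation of the subtracted words.

Let $P$ be a period lattice, and fix a typical $\om$. It contains $a$ starting at a position $n$ so large that $B^nG_V$ projects into $P$. By \eqref{eq:change}, the points $\la_0+B^ne_i$ lie in $\La$. They belong to the $V$-cluster $C$ of $\la_0$, which by assumption is a single $U$-cluster.

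Put $G^*=\bigcup_kB^{-k}G_U$. For $p\in P$ and $\la\in C$, there is $\la'\in C$ such that $\la'-\la$ projects to $p$. We claim that
\[
\chi(p)=\la'-\la\bmod G^*
\]
depends only on $p$. For fixed $\la$, two choices of $\la'$ differ by an element of $\Delta\cap U\subset G^*$. Now let $\la_1,\la_2\in C$ satisfy $v=\la_2-\la_1\in O+U$, and put $v'=\la_2'-\la_1'$. Then $v,v'\in\Delta$ and $v-v'\in U$. With $k,b,b'$ from Lemma~\ref{lem:align}, both $B^kv+b-b'$ and $B^kv'+b-b'$ lie in $\Delta\cap U$. Hence $v-v'\in G^*$. Since $C$ is connected by such edges, the claim follows.

Consequently $\chi:P\to V/G^*$ is a homomorphism, and it sends the projection of $B^ne_i$ to $B^ne_i\bmod G^*$. Let $g\in G_V\cap U$. By \eqref{eq:rich}, the vector $B^{n+N}g$ is an integer combination of the $B^ne_i$, and it projects to $0$. So $B^{n+N}g\in G^*$. As $G_V\cap U$ is finitely generated, one power of $B$ maps all of it into $G_U$.
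\end{proof}

\section{The spectrum}\label{sec:spectrum}

We now study the spectral measures of the random tiling, a device used by Bhattacharya \cite{Bh}. The idea of extracting invariant subspaces from invariant zero sets of trigonometric polynomials comes from \cite{CHR,LW2}.

Translations act unitarily on square integrable functions of $\La$ by $\tau_vf(\La)=f(\La-v)$. For $\phi\in C_c(\R^d)$ put $N_\phi(\La)=\sum_{\la\in\La}\phi(\la)$, and let $\mathcal N$ be the closed span of these functions. It is translation invariant.

Let $V'$ be as in Proposition~\ref{prop:step}, and let $L$ be the image of $G_V$ in $V/V'$. Let $\T$ be the dual torus of $L$, written additively, and let $\beta$ be the expanding endomorphism of $\T$ dual to $B$. We also regard points of $\T$ as characters of $G_V$.

The lattice $L$ acts on the space $\mathcal H$ of $V'$-invariant functions in $\mathcal N$. Let $\gamma$ be a measure of maximal spectral type for this action. Thus a Borel subset of $\T$ is $\gamma$-null if and only if it is null for the spectral measure of every $f\in\mathcal H$. For closed $Z\subset\T$, let $\Sigma(Z)$ be the support of $\gamma|_Z$.

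By \eqref{eq:subst}, the map $S\La=\D+B\La$ preserves the law of $\La$. Composition with $S$ maps $\mathcal N$ into itself, and $(\tau_{Bv}f)\circ S=\tau_v(f\circ S)$. So for $f\in\mathcal H$ we have $f\circ S\in\mathcal H$, and its spectral measure is the image of that of $f$ under $\beta$. Hence $\beta_*\gamma\ll\gamma$, and
\begin{equation}\label{eq:forward}
\beta\,\Sigma(Z)\subset\Sigma(\beta Z).
\end{equation}

\begin{lemma}\label{lem:zeros}
There is a trigonometric polynomial $Q$ on $\T$ with $Q(0)>0$ which vanishes on $\Sigma(\T)\setminus\{0\}$.
\end{lemma}

\begin{proof}
For $x\in\R^d$, define the function $t_x(v)=1_T(x+v)$ on $V$. Let $L^*$ be the group of $\xi\in V^*$ which take integer values on $G_V$. Let $Y\subset V^*$ be the union of $L^*$ and the set of $\xi$ such that
\begin{equation}\label{eq:Y}
\widehat{t_x}(\xi+k)=0\quad\text{for all $k\in L^*$ and almost all $x$.}
\end{equation}
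The set $Y$ is closed and symmetric.

Fix a typical $\La$. Since $V$ is splitting, a $V$-cluster is a finite union $\bigcup_{i=1}^l(y_i+\La_i)$, where the $y_i\in\La$ are distinct modulo $V$ and $\La_i\subset G_V$. Its region is preserved by $V$. So for almost every $x$,
\begin{equation}\label{eq:slices}
\sum_{i=1}^lt_{x-y_i}*\delta_{\La_i}\quad\text{is constant a.e. on $V$.}
\end{equation}

Let $\xi\ne0$ be such that $x\mapsto\widehat{t_x}(\xi)$ is not zero almost everywhere. This function has bounded support modulo $V$, and translations in $V$ multiply it by scalars. Distinct translates of a non-zero integrable function are linearly independent. So the functions $x\mapsto\widehat{t_{x-y_i}}(\xi)$ are linearly independent modulo null sets, and there are points $z_1,\dots,z_l$ satisfying \eqref{eq:slices} with $\det\bigl(\widehat{t_{z_j-y_i}}(\xi)\bigr)\ne0$.

Let $F=\det(t_{z_j-y_i})$, with convolution as the product. By Cramer's rule, each $F*\delta_{\La_i}$ is constant. Since $\widehat F$ is smooth and $\widehat F(\xi)\ne0$, the distribution $\widehat{\delta_{\La_i}}$ vanishes near $\xi$. This distribution is $L^*$-periodic, so its support lies in $Y$.

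The function $v\mapsto N_\phi(\La-v)$ on $V$ is a finite sum of convolutions of such $\delta_{\La_i}$ with compactly supported functions. It is therefore annihilated by convolution with any Schwartz function whose Fourier transform has compact support disjoint from $Y$. So for the action of $V$, the spectral measure of each $f\in\mathcal N$ is carried by $Y$. If $f\in\mathcal H$, it is carried by $Y\cap(V')^\perp$, and its image in $(V')^\perp/L^*=\T$ is the spectral measure for $L$.

Put $h(x)=\int_{V'}1_T(x+v)\,dv$. This is a bounded, compactly supported, non-negative function on $\R^d/V'$. For $\xi\in(V')^\perp$, condition \eqref{eq:Y} says that, for almost every $x$, all Fourier coefficients of the $L$-periodization of $v\mapsto h(x+v)e^{-2\pi i\xi(v)}$ vanish. Hence $\sum_{\ell\in L}h(x+\ell)e^{-2\pi i\xi(\ell)}=0$ almost everywhere. We may thus take
\[
Q(\xi)=\sum_{\ell\in L}e^{-2\pi i\xi(\ell)}\int h(x+\ell)h(x)\,dx .\qedhere
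\]
\end{proof}

We will use the theorem of Evertse, Schlickewei and Schmidt \cite[Theorem~1.1]{ESS} in the following form. Let $c_1,\dots,c_l$ be non-zero complex numbers, and let $\Gamma\subset\mathbb C^*$ be a subgroup of rank at most $r$. Consider the solutions of $c_1z_1+\dots+c_lz_l=0$ with $z_i\in\Gamma$ in which no proper non-empty subsum vanishes. Up to a common factor, their number is bounded in terms of $l$ and $r$.

\begin{lemma}\label{lem:cosets}
Let $\beta$ be an expanding endomorphism of a torus $W\ne\{0\}$. Suppose that $\Sigma\subset W$, that $\beta\Sigma\subset\Sigma$, and that a non-zero trigonometric polynomial vanishes on $\Sigma$. Then $\Sigma$ is covered by finitely many cosets of proper subtori, each of these subtori being invariant under a power of $\beta$.
\end{lemma}

\begin{proof}
Write the polynomial as $\sum c_i\chi_i$, with distinct characters $\chi_i$ and $c_i\ne0$. For $\eta\in\Sigma$ and $n\ge0$, choose a minimal vanishing subsum of $\sum c_i\chi_i(\beta^n\eta)$. For fixed $\eta$, the numbers $\chi_i(\beta^n\eta)$ lie in a group of rank at most $\dim W$. By the theorem just quoted, there is $N$, independent of $\eta$, such that some $n<n'\le N$ give the same set of indices and proportional solutions. So $\eta$ lies in the kernel of one of the finitely many characters
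\[
(\chi_i/\chi_j)\circ(\beta^{n'}-\beta^n),\qquad i\ne j,\quad n<n'\le N.
\]
They are non-trivial, since $\beta^{n'}-\beta^n$ is onto.

Finite unions of cosets of subtori are closed under finite intersections and under $\beta^{-1}$, and they satisfy the descending chain condition. Let $Z=\bigcup_i(\eta_i+W_i)$ be the smallest one containing $\Sigma$. By the above, all $W_i$ are proper, and by minimality $Z\subset\beta^{-1}Z$. Each $\beta(\eta_i+W_i)$ then lies in a single one of these cosets, so $\beta W_i\subset W_{\rho(i)}$ for some map $\rho$ of the index set.

Choose $n\ge1$ with $\rho^{2n}=\rho^n$. For $j=\rho^n(i)$ we have $\beta^nW_i\subset W_j=\beta^nW_j$. Since $\beta$ is invertible on the Lie algebra, $W_i\subset W_j$. Now replace $\eta_i+W_i$ by $\eta_i+W_j$.
\end{proof}

The following is a version of Solomyak's criterion for eigenvalues \cite{So}.

\begin{lemma}\label{lem:eigen}
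Let $H\subset\R^d$ be a group with $BH\subset H$, and let $\eta$ be a character of $H$. If $f\ne0$ is square integrable and $\tau_vf=\eta(v)f$ for all $v\in H$, then $\eta(B^nv)\to1$ for all $v\in H\cap\Delta$.
\end{lemma}

\begin{proof}
Write $v=\sum_{j=0}^{k-1}B^j(a_j'-a_j)$, and regard $f$ as a function of $\om$. Let $E_n$ be the event that $\om_n\dots\om_{n+k-1}=a$. For $\om\in E_n$, obtain $\om'$ by replacing this block with $a'$. The map $\om\mapsto\om'$ preserves measure, and $f(\om')=\eta(B^nv)f(\om)$ by \eqref{eq:change}. Approximating $f$ by functions of finitely many coordinates, we find
\[
\int_{E_n}|f(\om')-f(\om)|^2\to0,\qquad\int_{E_n}|f|^2\to m^{-k}\|f\|^2>0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:periodic}
If every periodic subspace of $V$ is untwisted, then $V'$ is periodic.
\end{lemma}

\begin{proof}
Let $W\subset\T$ be a subtorus invariant under a power of $\beta$. Let $U\subset V$ be the preimage of the span of its annihilator $W^\perp\subset L$. Then $U$ is invariant, $G_V$ projects onto a lattice in $V/U$, and $G_V\cap U$ projects onto $W^\perp$. We prove by induction on $\dim W$ that
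\begin{enumerate}
\item[(i)] $\Sigma(W)$ is finite;
\item[(ii)] $U$ is periodic;
\item[(iii)] $\Sigma(\eta+W)$ is finite for every $\eta\in\T$.
\end{enumerate}
The lemma is (ii) for $W=\T$. Passing to a power, we assume $\beta W=W$. Note that if an orbit of an expanding toral endomorphism tends to $0$, then it is eventually $0$.

(i) We may assume $W\ne\{0\}$. By \eqref{eq:forward}, $\beta\Sigma(W)\subset\Sigma(W)$. If $\chi$ is a non-trivial character of $W$, then $(1-\chi)Q|_W$ is a non-zero trigonometric polynomial vanishing on $\Sigma(W)$, by Lemma~\ref{lem:zeros}. By Lemma~\ref{lem:cosets}, the measure $\gamma|_W$ is carried by finitely many cosets of smaller invariant subtori. Apply (iii) to these.

(ii) By (i), each $\eta\in\Sigma(W)$ is an atom of $\gamma$, hence an eigenvalue for $G_V$. By Lemma~\ref{lem:eigen}, $\beta^n\eta\to0$. So there is $n$ such that $\beta^n$ vanishes on $\Sigma(W)$. A $U$-invariant function in $\mathcal N$ lies in $\mathcal H$ and has spectral measure carried by $W$. It is therefore invariant under $B^nG_V$.

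By the mean ergodic theorem, this applies to the conditional expectation of $N_\phi$ with respect to the $U$-invariant events. For $\phi\ge0$, this expectation vanishes, almost surely, exactly when $N_\phi(\La-v)=0$ for all $v$ in a countable dense subset of $U$, that is, when $\La+U$ misses $\{\phi>0\}$. Let the sets $\{\phi>0\}$ run through a countable base of the topology. Since $\La+U$ is closed, it is almost surely preserved by $B^nG_V$.

(iii) We may assume $\gamma(\eta+W)>0$. Then some non-zero $f\in\mathcal H$ has spectral measure carried by $\eta+W$, so $\tau_vf=\eta(v)f$ for $v\in G_V\cap U$. By Lemma~\ref{lem:eigen}, $\eta(B^nv)\to1$ for all $v\in G_U$. By (ii) and the hypothesis, $U$ is untwisted, so the same holds for all $v\in G_V\cap U$. This means that $\beta^n\eta\to0$ in $\T/W$, whence $\beta^n\eta\in W$ for some $n$. By \eqref{eq:forward}, the finite-to-one map $\beta^n$ sends $\Sigma(\eta+W)$ into the finite set $\Sigma(W)$.
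\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
If $U^+\ne V$ for some periodic $U$, then $U^+$ is the required subspace, by Lemma~\ref{lem:span}. Otherwise every periodic subspace is untwisted, by Lemma~\ref{lem:untwisted}. By Lemma~\ref{lem:periodic}, $V'$ is periodic, and so it is untwisted too. Thus $G_{V'}$ contains $B^k(G_V\cap V')$ for some $k$, and is dense in $V'$. By Proposition~\ref{prop:step}, applied to $V'$, this is only possible if $V'=\{0\}$. So $\{0\}$ is periodic, and it is splitting.
\end{proof}

\end{document}
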